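\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}

\def\CC{{\mathbb C}}
\def\RR{{\mathbb R}}
\def\QQ{{\mathbb Q}}
\def\ZZ{{\mathbb Z}}
\def\PP{{\mathbb P}}
\def\KK{{\cal K}}
\def\FF{{\cal F}}
\def\Mah{{\sf M}}

\newcommand {\eps} {\epsilon}
\newcommand {\ra} {\rightarrow}
\newcommand {\st} {{}^\ast}
\newcommand {\BOX} {\hfill \rule{2mm}{2mm} \bigskip}
\newcommand {\pf} {\noindent{\bf Proof:} }

\newtheorem {lemma} {LEMMA} [section]
\newtheorem {theorem}[lemma]{THEOREM}
\newtheorem {prop}[lemma]{PROPOSITION}
\newtheorem {cor}[lemma]{COROLLARY}
\newtheorem {definition}[lemma]{DEFINITION}

\numberwithin{equation}{section}

\begin{document}

\title{Entire Functions of Slow Growth Do Not Define the Real Line}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

An expansion of the complex field is called {\it quasiminimal} if
every subset of $\CC$ which is definable in it, with parameters, is
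countable or has countable complement. Zilber \cite{Zi} conjectured
that $(\CC,+,\cdot,\exp)$ is quasiminimal, and Koiran asked whether
this could remain true with arbitrary entire functions of one variable
in place of $\exp$ (see \cite{Ki}). Dembner \cite{De} has recently
shown that it does not. In two variables, Fatou--Bieberbach maps give
counterexamples, as Zilber had noted, and Frank \cite{Fr} has defined
the real line from an explicit such map of exponential type. These
examples leave open the problem of which entire functions define $\RR$,
and in particular whether any bound on the growth of a transcendental
function can prevent it from doing so. In this paper we show that there
is such a bound, and we find the best one on the scale of logarithmic
order.

For an entire function $f$ on $\CC^n$, let $M_f(r)$ be the maximum of
$|f|$ on the polydisk of radius $r$. The {\it logarithmic order} of $f$
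is the infimum of the numbers $\rho\geq 1$ such that
$\log M_f(r)\leq(\log r)^\rho$ for all large $r$. We call $f$
{\it slow} if its logarithmic order is $1$. In one variable,
$\sum c_jz^j$ is slow exactly when $c_j=O(\exp(-j^k))$ for every $k$.
We call a compact set $E\subset\CC$ {\it thin} if there is a constant
$C$ such that, for all small $r>0$, it can be covered by at most
$(\log 1/r)^C$ disks of radius $r$. A countable union of thin sets has
Hausdorff and packing dimension zero. Our main result is the following.

\begin{theorem} \label{thm:1}
Expand the complex field by all slow entire functions, in all numbers
of variables. If $S\subseteq\CC$ is definable with parameters in this
structure, then $S$ or $\CC\setminus S$ is contained in a countable
union of thin sets. In particular, $\RR$ is not definable.
\end{theorem}

There is no restriction here on the quantifiers in the definition of
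$S$. It follows that every definable subset of $\CC$ is Lebesgue
measurable, and that neither complex conjugation nor any nonempty
bounded open set is definable. On the other hand, this structure does
define $\ZZ$ (see section 6).

Earlier positive results concern functions whose algebraic relations
are completely understood. Quasiminimality is known for the complex
powers, by Gallinaro and Kirby \cite{GK}, and for certain generic
entire functions of Liouville type, by Dmitrieva (see \cite{De}),
following work of Wilkie \cite{Wi1} and Koiran \cite{Ko}. In
theorem~\ref{thm:1} the functions may satisfy any identities at all,
and overdetermined systems formed from them may have solutions. To our
knowledge it is the first result of this kind under a hypothesis on
growth alone. Its closest relatives in complex analysis are the
Casorati--Weierstrass theorems for holomorphic maps of slow growth,
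such as those of Sibony and Wong \cite{SW}, which concern the image of
a single map.

\smallskip

The next two theorems show that theorem~\ref{thm:1} is sharp in two
respects. First, no bound on growth which admits transcendental
functions will make the exceptional sets countable.

\begin{theorem} \label{thm:2}
Let $\psi(r)\ra\infty$ as $r\ra\infty$. There is an entire function $f$
on $\CC^3$ with $\log M_f(r)\leq\psi(r)\log r$ for large $r$ such that
$(\CC,+,\cdot,f)$ is not quasiminimal.
\end{theorem}

Second, the logarithmic order cannot be increased.

\begin{theorem} \label{thm:3}
For every $\eps>0$ there is an entire function $f$ of several variables,
of logarithmic order at most $1+\eps$, such that $\RR$ is definable in
$(\CC,+,\cdot,f)$.
\end{theorem}

We do not know whether either example can be realized in one variable.
Since $\exp$ is not slow, our results do not decide Zilber's
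conjecture.

\smallskip

We prove theorem~\ref{thm:1} by building a back-and-forth system out of
analytic continuation, a plan which Wilkie \cite{Wi2} proposed for the
exponential function. The obstacles to continuation which we meet are
not analytic sets. They can be Cantor sets, and when parameters move
we have to continue their points as well, which produces further
obstacles. Our main tool is a class of Riemann domains, which we call
controlled, to which algebraic paths can be lifted as long as they keep
away from a hypersurface of low degree. Slow functions give such
domains because their Taylor polynomials approximate them extremely
well. The central result, proposition~\ref{prop:pieces}, says that the
compact open subsets of the fibers of an obstacle again form a
controlled domain. The individual points of these fibers are then
recovered by Stone duality.

\smallskip

Section 2 contains elementary estimates for algebraic functions.
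Controlled domains are introduced in section 3, and their complements
are studied in section 4. Section 5 proves theorem~\ref{thm:1}, and
section 6 gives the two examples.


\section{Algebraic functions along good paths}

In this section we fix our orders of magnitude and prove the three
lemmas on polynomials which underlie the rest of the paper. On $\CC^n$
we always use the maximum norm, so that balls are polydisks.

\subsection{Orders of magnitude}

To avoid long chains of constants we use nonstandard analysis, in the
spirit of \cite{LR}. We work in a nonprincipal countable ultrapower and
write $\st X$ for the extension of $X$. Let $D$ be an infinite positive
integer. A real number is {\it small} if its modulus is at most $D^k$
for some standard $k$. A number or vector $z$ is {\it moderate} if
$\log(1+|z|)$ is small. A positive number is {\it visible} if its
reciprocal is moderate, and a nonnegative number is {\it negligible} if
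it is not visible. A moderate number raised to a small positive power
is moderate. We will often use the following remark, which holds
because a supremum is approximated by elements of the set.
\begin{equation}\label{eq:sup}
\parbox{0.82\textwidth}{A nonempty internal set of moderate positive
numbers has moderate supremum, and one of visible numbers has visible
infimum.}
\end{equation}

In nonstandard arguments, paths are internal continuous maps on
$\st[0,1]$, and words such as compact and finite have their transferred
meaning. A {\it polynomial} will be an internal polynomial of small
degree in a standard number of variables. Its coefficients are
arbitrary.

For a nonzero polynomial $h$ on $\st\CC^d$, let $\Mah(h)$ be its Mahler
measure, the geometric mean of $|h|$ on the unit torus. It is
multiplicative, and the coefficient of $x^j$ in $h$ has modulus at most
$\Mah(h)\prod_i\binom{\deg h}{j_i}$ by \cite{Ma}. Hence
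\begin{equation}\label{eq:mahler}
|h(x)|\leq \Mah(h)\,(1+|x|)^{d\deg h}.
\end{equation}

\begin{definition}
A path $\gamma$ in $\st\CC^d$ is $h$-good if, for all $t$, the point
$\gamma(t)$ is moderate and $|h(\gamma(t))|/\Mah(h)$ is visible. A
statement holds for all good $\gamma$ if there is a nonzero polynomial
$h$ such that it holds for every $h$-good $\gamma$.
\end{definition}

Subpaths and reversals of $h$-good paths are $h$-good. By
(\ref{eq:mahler}), an $h$-good path is good for every factor of $h$.
So we may combine any standard finite number of statements which hold
for all good $\gamma$.

A {\it test system} of length $k$, where $k$ is standard, is a list
$\tau=(P_1,\ldots,P_k)$ of nonzero polynomials $P_i(x,y)$ on
$\st\CC^d\times\st\CC$. A {\it $\tau$-point} over $x$ is a point
$\alpha\in\st\CC^k$ with $P_i(x,\alpha_i)=0$ for all $i$. A
{\it $\tau$-path} over $\gamma$ is a path $\alpha$ such that
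$\alpha(t)$ is a $\tau$-point over $\gamma(t)$ for all $t$. For all
good $\gamma$, the leading coefficients in $y$ of the $P_i$ do not
vanish on $\gamma$, so the roots of each $P_i(\gamma(t),\cdot)$ can be
labeled continuously in $t$. The number of $\tau$-points over
$\gamma(t)$ is then small, and each lies on a $\tau$-path.

\subsection{Steady functions}

A path $\phi$ in $\st\CC$ is {\it steady} if there is a moderate
$\Lambda$ with $|\phi(t)|\leq\Lambda|\phi(t')|$ for all $t,t'$. This
includes the case $\phi\equiv 0$.

\begin{lemma}\label{lem:steady}
Let $\tau$ be a test system of length $k$ and $p$ a polynomial on
$\st\CC^k$. For all good $\gamma$ and all $\tau$-paths $\alpha$ over
$\gamma$, the function $p\circ\alpha$ is steady.
\end{lemma}

\pf Take the product of $y-p(\alpha)$ over all $\tau$-points $\alpha$
over $x$, with multiplicities, and clear denominators by a small power
of the leading coefficients of the $P_i$. This gives a nonzero
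polynomial $Q(x,y)=\sum_{j\leq\nu}q_j(x)y^j$ such that, for all good
$\gamma$, the function $\phi=p\circ\alpha$ satisfies
$Q(\gamma(t),\phi(t))=0$. Require also that $\gamma$ be good for the
product of the nonzero $q_j$. For these $q_j$, the numbers
$\log(|q_j(\gamma(t))|/\Mah(q_j))$ are then uniformly small.

If $\phi(t)\neq 0$, then the two largest terms of
$\sum q_j(\gamma(t))\phi(t)^j$ differ in modulus by a factor of at most
$\nu$. If their indices are $i<j$, then $\log|\phi(t)|$ is within a
small distance of the constant
$(j-i)^{-1}\log(\Mah(q_i)/\Mah(q_j))$. Thus $\log|\phi|$ takes its
values in the union of $\{-\infty\}$ and a small number of compact
intervals of small length. By continuity, either $\phi\equiv 0$ or the
oscillation of $\log|\phi|$ is at most the total length of these
intervals. \BOX

\begin{lemma}\label{lem:gap}
Consider an internal family of a small number of steady functions. For
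any visible $\delta$ and moderate $R_0>0$, there are a visible
$\rho\leq\delta$ and a moderate $R\geq R_0$ such that, for
$\lambda=\rho$ and for $\lambda=R$, each function $\phi$ of the family
satisfies $|\phi|\leq\lambda/4$ everywhere or $|\phi|\geq 4\lambda$
everywhere.
\end{lemma}

\pf By (\ref{eq:sup}), one constant $\Lambda$ serves for the whole
family. Each $\phi$ excludes an interval of values of $\log\lambda$ of
length at most $\log 16\Lambda$, and the sum of these lengths is small.
\BOX

\subsection{Adding one variable}

\begin{lemma}\label{lem:plane}
Let $h(x,\zeta)$ be a nonzero polynomial on $\st\CC^d\times\st\CC$. For
all good $\gamma$ in $\st\CC^d$, the following hold.
\begin{itemize}
\item[\rm (a)] The roots $r_j(t)$ of $h(\gamma(t),\cdot)$ can be
labeled continuously. Every continuous root is steady, and so is the
difference of any two.
\item[\rm (b)] If $\zeta(t)$ is a moderate path which is always at a
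visible distance from the $r_j(t)$, then $(\gamma,\zeta)$ is $h$-good.
\item[\rm (c)] Let $\delta$ be visible and $R_0$ moderate. There are a
visible $\rho\leq\delta$, a moderate $R\geq R_0$, disjoint closed disks
of radius $\rho$ centered at some of the $r_j(t)$, and an internal
isotopy $\Theta_t$ of $\{|\zeta|\leq R\}$ which starts at the identity
and carries these disks along by translations, with two properties.
Every continuous root with $|r(0)|\leq R$ stays within $\rho/4$ of one
of the centers. If $|\zeta|\leq R$ and $\zeta$ is not interior to one of
the disks at time $0$, then $t\mapsto(\gamma(t),\Theta_t(\zeta))$ is
$h$-good.
\end{itemize}
\end{lemma}

\pf Part (a) follows from lemma~\ref{lem:steady} with $\tau=(h,h)$.

For (b), write $h=\sum q_j(x)\zeta^j$ and let $\gamma$ be good for the
product of the nonzero $q_j$. Put $u=h(\gamma(t),\cdot)$. Each quotient
$|\zeta(t)-r_j(t)|/\max(1,|r_j(t)|)$ is visible, and hence so is
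$|u(\zeta(t))|/\Mah(u)$. Next,
$\Mah(u)\geq 2^{-\deg h}\max_j|q_j(\gamma(t))|$, which is at least a
visible multiple of $\max_j\Mah(q_j)$. Finally, (\ref{eq:mahler}) on the
unit torus shows that $\Mah(h)$ is at most a moderate multiple of
$\max_j\Mah(q_j)$.

For (c), we may take $\delta\leq 1$ and $R_0\geq 4$. Apply
lemma~\ref{lem:gap} to the roots and their differences. The roots with
$|r_j|\geq 4R$ stay at distance at least $3R$ from $\{|\zeta|\leq R\}$.
Among the others, $|r_i-r_j|\leq\rho/4$ is an equivalence relation
independent of $t$, and inequivalent roots stay at least $4\rho$ apart.
Take one center from each class. The disks then move continuously and
disjointly inside $\{|\zeta|<R\}$. Such a motion extends to an isotopy:
subdivide the time interval finely and compose translations multiplied
by cut-off functions. A point which is not interior to a disk is at
distance at least $3\rho/4$ from all the roots, so (b) applies. \BOX

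We also record a fact about rays. Suppose that a point of $\st\CC$ is at
a visible distance $\geq\delta$ from each of a small number of points.
The rays from it which pass within $\delta'<\delta$ of a given one of
them fill an angle of at most $\pi\delta'/\delta$. Therefore:
\begin{equation}\label{eq:ray}
\parbox{0.82\textwidth}{Every angle of standard positive size at that
point contains a ray which stays at a visible distance from all the
given points.}
\end{equation}


\section{Controlled Riemann domains}

By a {\it domain} over $\CC^N$ we mean a second countable Hausdorff
space $X$, not necessarily connected, with a local homeomorphism
$\pi:X\ra\CC^N$. A {\it morphism} of domains is a continuous map over
$\CC^N$. We recall three standard facts. Two lifts of a path which agree
at one point are equal. The graph of a morphism is open and closed in
the fiber product. If $H(s,t)$ is a homotopy in $\CC^N$, and each path
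$H(s,\cdot)$ lifts starting from a given continuous lift of
$H(\cdot,0)$, then the resulting lift of $H$ is continuous (the
monodromy theorem).

If $a\in\CC^m$ with $m\leq N$, and $W\subseteq X$, we write $W_a$ for
the set of points of $W$ whose first $m$ coordinates are $a$. We define
$W|_U$ for $U\subseteq\CC^m$ in the same way.

\subsection{The definition and the first examples}

\begin{definition}\label{def:controlled}
A domain $X$ over $\CC^N$ is controlled if, for every infinite $D$,
there is an internal function $g_X:\st X\ra\st[0,\infty]$, called a
gauge, such that the set $X^\sharp$ of points of moderate gauge has the
following properties.
\begin{itemize}
\item[\rm (C1)] $\st K\subseteq X^\sharp$ for every compact
$K\subseteq X$.
\item[\rm (C2)] If $e\in X^\sharp$, then $\pi(e)$ is moderate, and there
is an internal continuous section of $\pi$ through $e$, with values in
$X^\sharp$, over a ball of visible radius about $\pi(e)$.
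\item[\rm (C3)] For each test system $\tau$ of length $N$, the following
holds for all good $\gamma$. If $\alpha$ is a $\tau$-path over $\gamma$,
then every point of $X^\sharp$ over $\alpha(0)$ is the initial point of
a lift of $\alpha$ which lies in $X^\sharp$.
\end{itemize}
\end{definition}

We refer to the image of a section as in (C2) as a ball about $e$. If
$K\subseteq X^\sharp$ is internal, then one visible radius works for all
$e\in K$. To see this, apply (\ref{eq:sup}) to the infimum, for each
$e\in K$, of the $\Lambda\geq 1$ such that there is a ball of radius
$1/\Lambda$ about $e$ on which $g_X\leq\Lambda$.

The next lemma is the only place where the growth hypothesis is used.

\begin{lemma}\label{lem:basic}
If $F$ is a slow entire function on $\CC^N$, then $\{F\neq 0\}$ is
controlled. In particular, $\CC^N$ is controlled.
\end{lemma}

\pf Take the gauge $\max(|z|,1/|F(z)|)$. Then (C1) is clear, and (C2)
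holds because $F$ and its derivatives are moderate at moderate points.
Let $p$ be the Taylor polynomial of $F$ of degree $D$, and let $z$ be
moderate. For any large standard $k$, put $R=\exp(D^k)$. Then
$|z|\leq R^{1/2}$ and $\log M_F(R)\leq D^{k+1/2}$, so Cauchy's estimates
on the line through $z$ give
$$ |F(z)-p(z)|\leq 2M_F(R)R^{-D/2}\leq 2\exp(D^{k+1/2}-D^{k+1}/2). $$
Hence $|F(z)-p(z)|$ is negligible. By lemma~\ref{lem:steady}, for all
good $\gamma$ the coordinates of $\alpha$ and the function
$p\circ\alpha$ are steady. So if $\alpha(0)$ has moderate gauge, then so
does every $\alpha(t)$. \BOX

\begin{lemma}\label{lem:ops}
The following are controlled.
\begin{itemize}
\item[\rm (a)] Open and closed subsets, finite disjoint unions and finite
fiber products of controlled domains.
\item[\rm (b)] The pull back of a controlled domain by a map
$\CC^{N'}\ra\CC^N$ each of whose components is a coordinate or a
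constant.
\item[\rm (c)] The image of a controlled domain under a morphism. In
particular, so is a finite union of controlled open subsets of a domain.
\end{itemize}
\end{lemma}

\pf In (a) use the given gauges, taking their maximum on a fiber
product. In (b) use $\max(|z|,g_X(e))$ at the point $(z,e)$, and note
that the image of a $\tau$-path is a path for another test system. In
(c) use the infimum of the gauge over the preimages of a point. Each
compact subset of the image is covered by a compact set upstairs, and
balls and lifts are carried to balls and lifts. \BOX

\subsection{Components of the fibers}

Let $X$ be a domain over $\CC^m\times\CC$. Write $e\sim e'$ if $e$ and
$e'$ lie in the same connected component of one of the Riemann surfaces
$X_a$, $a\in\CC^m$. The set ${\cal R}(X)$ of such pairs is open in
$X\times_{\CC^m}X$, and so it is a domain over $\CC^{m+2}$.

\begin{prop}\label{prop:components}
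If $X$ is controlled, then so is ${\cal R}(X)$.
\end{prop}

\pf As the gauge of $(e,e')$ take the infimum, over all paths joining
$e$ to $e'$ in their fiber, of the supremum of $g_X$ on the path. By
(\ref{eq:sup}), this is moderate exactly when some such path lies in
$X^\sharp$. Translating a joining path to nearby fibers, and adding
short segments at its ends, gives (C1) and (C2).

For (C3), let $\tau=(P_1,\ldots,P_{m+2})$, and write a $\tau$-path as
$(\alpha,c,c')$. Apply (C3) for $X$ to the test system
$(P_1,\ldots,P_m,y-\zeta)$, with parameters $(x,\zeta)$, to obtain a
polynomial $h_0(x,\zeta)$. Put
$$ h(x,\zeta)=h_0(x,\zeta)P_{m+1}(x,\zeta)P_{m+2}(x,\zeta). $$
For all good $\gamma$, lemma~\ref{lem:plane} holds for $h$, and (C3) for
$X$ applies to $(\alpha,c)$ and to $(\alpha,c')$. Note that $c$ and $c'$
are continuous roots of $h(\gamma,\cdot)$.

Let $e(0)$ and $e'(0)$ be joined by a path $\beta$ in
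$X^\sharp\cap\st X_{\alpha(0)}$, and let $e(t)$ and $e'(t)$ be the lifts
of $(\alpha,c)$ and $(\alpha,c')$ starting at these points. Choose a
visible $\delta\leq 1$ so that every point of these three paths has a
ball of radius $10\delta$ in $X^\sharp$. Apply
lemma~\ref{lem:plane}(c), with $R_0$ so large that the last coordinate
is bounded by $R_0$ on all of these balls. Let $u$ and $u'$ be points on
the boundaries of the disks which contain $c(0)$ and $c'(0)$. Prolong the
projection of $\beta$ by segments so that it runs from $u$ to $u'$,
approximate it by a polygonal path, and replace each passage through a
disk by an arc of its boundary. The resulting path $\beta_1$ avoids the
interiors of the disks. It has a lift in $X^\sharp$, over $\alpha(0)$,
which joins the ball about $e(0)$ to the ball about $e'(0)$.

For each $s$, the path $t\mapsto(\gamma(t),\Theta_t(\beta_1(s)))$ is
$h_0$-good. So $t\mapsto(\alpha(t),\Theta_t(\beta_1(s)))$ lifts in
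$X^\sharp$, and by the monodromy theorem these lifts depend continuously
on $s$. Since $|\Theta_t(u)-c(t)|\leq 2\rho$, uniqueness of lifts shows
that the lift with $s=0$ stays in the ball about $e(t)$. Likewise the
lift with $s=1$ stays in the ball about $e'(t)$. Thus $e(t)$ and $e'(t)$
are joined by a path in $X^\sharp\cap\st X_{\alpha(t)}$ for every $t$.
\BOX

\subsection{Safe paths}

\begin{definition}
A controlled closed set over $\CC^N$ is a set $W=X\setminus G$, given
together with a controlled domain $X$ over $\CC^N$ and a controlled open
subset $G\subseteq X$.
\end{definition}

By lemmas \ref{lem:basic} and \ref{lem:ops}, controlled closed sets are
preserved by fiber products, by the pull backs of
lemma~\ref{lem:ops}(b), and by intersection with the zero set of
$F\circ\pi$ for a slow function $F$.

Fix $W=X\setminus G$. Call a path in $\st\CC^N$ {\it safe} if every
point of $X^\sharp$ over a point of the path lies on a lift of the whole
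path in $X^\sharp$, and the same is true for $G^\sharp$. Concatenations
of safe paths are safe, and segments of negligible length are safe by
(C2). By uniqueness of lifts,
\begin{equation}\label{eq:safe}
\parbox{0.82\textwidth}{if a lift to $\st X$ of a part of a safe path
meets $G^\sharp$, then it lies in $G^\sharp$.}
\end{equation}
Property (C3) provides safe paths only away from a hypersurface. The
next lemma provides them through every moderate point of a fiber. Its
proof treats one coordinate at a time, as in a cylindrical
decomposition.

\begin{lemma}\label{lem:track}
Let $\tau$ be a test system of length $k\leq N$. It can be extended to a
test system $\hat\tau$ of length $N$ such that the following hold for
all good $\gamma$, all $\tau$-paths $\alpha$ over $\gamma$ and all
moderate $y\in\st\CC^{N-k}$.
\begin{itemize}
\item[\rm (a)] There is a safe path starting at $(\alpha(0),y)$ whose
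first $k$ coordinates trace out $\alpha$, up to a monotone change of
parameter.
\item[\rm (b)] Either $|y-b|$ is negligible for some $\hat\tau$-point
$(\alpha(0),b)$ over $\gamma(0)$, or for every moderate $R$ there is a
safe path in $\{\alpha(0)\}\times\st\CC^{N-k}$ from $(\alpha(0),y)$ to a
point of norm greater than $R$.
\end{itemize}
\end{lemma}

\pf We use descending induction on $k$. For $k=N$, part (a) is (C3) for
$X$ and $G$, and (b) is trivial. Let $k<N$. Let $\tau'$ be the test
system of length $k+1$, with parameters $(x,\zeta)$, which extends
$\tau$ by setting the new coordinate equal to $\zeta$. By induction the
lemma holds for $\tau'$ and all $h$-good paths, for some $h(x,\zeta)$.
Let $\tau''$ be the test system of length $k+1$, with parameters $x$,
obtained by appending $h$ to $\tau$. Take $\hat\tau$ to be the extension
of $\tau''$ given by induction. For all good $\gamma$, the present lemma
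holds for $\tau''$ and lemma~\ref{lem:plane} holds for $h$.

Suppose that $y_1$ is at a negligible distance from a root $r_j(0)$ of
$h(\gamma(0),\cdot)$. Move $y_1$ to $r_j(0)$ along a segment, and apply
the induction hypothesis to the $\tau''$-path $(\alpha,r_j)$. This gives
both (a) and (b).

Otherwise $y_1$ is at a distance greater than some visible $\delta$ from
all these roots. Then $(\gamma(t),\Theta_t(y_1))$ is $h$-good for the
isotopy of lemma~\ref{lem:plane}(c), and (a) for $\tau'$ gives (a). For
(b), keep $\gamma$ and $\alpha$ at their initial values and move $y_1$ a
large moderate distance along a ray as in (\ref{eq:ray}). This is an
$h$-good path by lemma~\ref{lem:plane}(b), and we apply (a) for $\tau'$
again. \BOX


\section{Compact pieces of controlled closed sets}

Throughout this section, $W=X\setminus G$ is a controlled closed set
over $\CC^m\times\CC^n$, where $n=0$ is allowed. A {\it piece} of $W$
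over an open polydisk $U\subseteq\CC^m$ is an open subset $L$ of $W|_U$
which is proper over $U$. A piece is also closed in $W|_U$, so unions,
intersections and differences of two pieces are pieces.

Every compact open subset of a fiber $W_a$ is the fiber of a piece over
a neighborhood of $a$. Indeed, it is cut out by a relatively compact open
subset of $X$ whose boundary misses $W_a$, and this boundary misses the
nearby fibers of $W$ too. By properness, two pieces which agree over $a$
agree near $a$.

\subsection{Thinness and the identity principle}

We first observe how thin sets arise. Let $E\subset\CC$ be compact, and
suppose that for every infinite $D$ the set $\st E$ lies within a
negligible distance of a small number of points. Let $\nu(D)$ be the
least number of disks of radius $e^{-D}$ which cover $E$. Then
$\log^+\nu(D)/\log D$ is finite for every infinite $D$, so it is bounded
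as $D\ra\infty$. Hence $E$ is thin.

\begin{lemma}\label{lem:finite}
Let $\tau$ be a test system of length $m$, and let $\hat\tau$, $\gamma$
and $\alpha$ be as in lemma~\ref{lem:track}. Let
$K\subseteq X^\sharp$ be an internal compact subset of
$\st X_{\alpha(0)}$ whose boundary in this fiber lies in $G^\sharp$. If
$e\in K\setminus G^\sharp$, then $\pi(e)$ is at a negligible distance
from a $\hat\tau$-point $(\alpha(0),b)$ over $\gamma(0)$.
\end{lemma}

\pf If not, lemma~\ref{lem:track}(b) gives a safe path in the fiber from
$\pi(e)$ to a point outside $\pi(K)$. Its lift from $e$ meets the
boundary of $K$, so $e\in G^\sharp$ by (\ref{eq:safe}). \BOX

\begin{cor}\label{cor:thin}
Let $a\in\CC^m$ and let $L$ be a compact open subset of $W_a$. Then each
coordinate projection of $L$ is thin, and $L$ is totally disconnected.
\end{cor}

\pf Choose a compact neighborhood $K$ of $L$ in $X_a$ with boundary in
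$G$. Apply lemma~\ref{lem:finite} to $\st K$, with $d=0$ and
$\tau=(y-a_1,\ldots,y-a_m)$. This shows that the projections are thin.
Thin sets are totally disconnected and $\pi$ is locally injective, which
gives the last statement. \BOX

\begin{prop}\label{prop:identity}
Let $L$ be a piece over $U$, and suppose that its image $E\subseteq U$
is not all of $U$. Then $E$ is nowhere dense. If $m=1$, then every
compact subset of $E$ is thin.
\end{prop}

\pf The set $E$ is closed in $U$. Let $m=1$. Choose a closed disk
$B\subset U\setminus E$, and let $U'\subset U$ be any closed disk
containing $B$. There is a compact set $K\subseteq X|_{U'}$ with
$K\cap W=L|_{U'}$ whose boundary in $X|_{U'}$ lies in $G$. Then
$K'=\partial K\cup K|_B$ is a compact subset of $G$.

Let $h(x)$ be a polynomial such that lemma~\ref{lem:track} holds for
$\tau=(y-x)$ and all $h$-good paths. Suppose that $e\in\st L$ lies over a
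point $a\in\st U'$ at a visible distance from the zeros of $h$. By
(\ref{eq:ray}) and lemma~\ref{lem:plane}(b) with $d=0$, there is an
$h$-good segment from $a$ to a point of $\st B$. Take a safe path over
this segment starting at $\pi(e)$, and lift it from $e$. The lift either
leaves $\st K$ or ends in $\st(K|_B)$, so it meets
$\st K'\subseteq G^\sharp$. By (\ref{eq:safe}), $e\in G^\sharp$, which
contradicts $e\in\st W$. Hence $\st(E\cap U')$ lies within a negligible
distance of the zeros of $h$, and $E\cap U'$ is thin.

For general $m$, apply this case to the disks obtained by fixing all
coordinates but one. Starting from a point of $U\setminus E$ and changing
one coordinate at a time, we can come arbitrarily close to any point of
$U$ without landing in $E$. \BOX

\subsection{The domain of pieces}

Identify two germs of pieces at $a\in\CC^m$ if they agree over a dense
open subset of a neighborhood of $a$. Let $\KK(W)$ be the space of all
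the resulting classes, for all $a$, with the usual topology on germs.
Each piece over $U$ gives a continuous section of $\KK(W)$ over $U$, and
each compact open set $L\subseteq W_a$, including the empty set, gives a
point $[L]\in\KK(W)_a$.

By proposition~\ref{prop:identity}, applied to the symmetric difference,
the sections given by two pieces over $U$ are equal or disjoint. So
$\KK(W)$ is Hausdorff. It is second countable, since every germ is cut
out, over a rational polydisk, by a finite union of members of a
countable basis of $X$. Thus $\KK(W)$ is a domain over $\CC^m$. Union,
intersection and difference are morphisms from
$\KK(W)\times_{\CC^m}\KK(W)$ to $\KK(W)$.

\begin{prop}\label{prop:pieces}
The domain $\KK(W)$ is controlled.
\end{prop}

\pf Define the gauge of a point $\xi$ over $a\in\st\CC^m$ to be the
infimum of
$$ \max\Big\{|a|,\ \sup_K g_X,\ \sup_{\partial K}g_G\Big\} $$
over all internal compact sets $K\subseteq\st X_a$ with
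$\partial K\subseteq\st G$ and $[K\cap\st W]=\xi$. Here boundaries are
taken in the fiber. The gauge of a finite union is at most the largest
gauge of its terms.

If $K\subseteq X^\sharp$ and $\partial K\subseteq G^\sharp$, then the
balls of (C2) can be taken with one visible radius. They allow us to
translate a neighborhood of $K$ homeomorphically into each fiber over a
ball of visible radius about $a$, keeping $K$ in $X^\sharp$ and
$\partial K$ in $G^\sharp$. This proves (C2). The same translation of a
standard $K$ proves (C1).

We turn to (C3). Let $\tau$ be a test system of length $m$, and let
$\hat\tau=(\tau,Q_1,\ldots,Q_n)$ be given by lemma~\ref{lem:track}. For
$1\leq j\leq n$, consider the test system
$$ \tau_j=(\tau,\,Q_1,\ldots,Q_{j-1},\,Q_j(x,y-\zeta)) $$
with parameters $(x,\zeta)$. Choose $h_j(x,\zeta)$ so that
lemma~\ref{lem:track} holds for $\tau_j$ and all $h_j$-good paths. For
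all good $\gamma$ we have lemma~\ref{lem:track} for $\tau$, property
(C3) of $X$ for $\hat\tau$, and lemma~\ref{lem:plane} for each $h_j$.
Fix such a $\gamma$ and a $\tau$-path $\alpha$ over it. A point of
$\KK(W)^\sharp$ over $\alpha(0)$ has the form $[L]$, where
$L=K\cap\st W$ with $K\subseteq X^\sharp$ and
$\partial K\subseteq G^\sharp$. We may assume that $\alpha$ is moderate,
by lemma~\ref{lem:steady}, and that $L\neq\emptyset$.

\medskip
We first carry a neighborhood of one point $e\in L$ along $\alpha$. By
lemma~\ref{lem:finite} there is a $\hat\tau$-path $(\alpha,b)$ over
$\gamma$ which starts at a negligible distance from $\pi(e)$. Lift it in
$X^\sharp$, starting in the ball about $e$. For a suitable visible
$\delta\leq 1$, the balls along this lift give an internal continuous map
$$ \Psi(t,v)\in X^\sharp,\qquad \pi\Psi(t,v)=(\alpha(t),b(t)+v),\qquad
v\in\st\CC^n,\ |v|\leq\delta. $$
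The balls of some visible radius about the points of $\partial K$ lie in
$G^\sharp$, and so they miss $e$. After decreasing $\delta$, we
therefore have $\Psi(0,v)\in K$ for all $v$. By lemma~\ref{lem:finite}
there is an internal set $\Sigma\subset\st\CC^n$ with a small number of
points such that
\begin{equation}\label{eq:sigma}
\Psi(0,v)\in G^\sharp\ \mbox{ whenever $v$ is at a visible distance from
$\Sigma$.}
\end{equation}

We claim that, for $j=n,n-1,\ldots,0$, there are a visible
$\delta_j\leq\delta$ and a closed polydisk $\Delta_j$ about $0$ in the
variables $v_{j+1},\ldots,v_n$, with visible radii at most $\delta$,
such that for all $t$
\begin{equation}\label{eq:wall}
\Psi(t,v)\in G^\sharp\ \mbox{ if }\ |v_1|,\ldots,|v_j|\leq\delta_j\
\mbox{ and }\ (v_{j+1},\ldots,v_n)\in\partial\Delta_j.
\end{equation}
For $j=n$ the boundary is empty and there is nothing to prove. Assume the
claim for some $j\geq 1$. By lemma~\ref{lem:gap}, there is a visible
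$\rho\leq\delta_j$ such that the circle $|\zeta|=\rho$ is at a visible
distance from the roots of $h_j(\gamma(t),\cdot)$ for all $t$, and from
the $j$-th coordinates of the points of $\Sigma$. For each $\zeta$ on
this circle, the path $t\mapsto(\gamma(t),\zeta)$ is $h_j$-good, and
$(\alpha,b_1,\ldots,b_{j-1},b_j+\zeta)$ is a $\tau_j$-path over it.

Consider a point
\begin{equation}\label{eq:face}
\Psi(t_1,(0,\ldots,0,\zeta,v')),\qquad |\zeta|=\rho,\quad
v'\in\Delta_j.
\end{equation}
By lemma~\ref{lem:track}(a), there is a safe path from its projection
along which $t$ decreases from $t_1$ to $0$ and the first $j$ coordinates
of $v$ are constant. Follow this path until $v'$ first reaches
$\partial\Delta_j$, or to its end if this never happens. The part we have
followed is lifted by $\Psi$, and the lift ends in $G^\sharp$, by
(\ref{eq:wall}) in the first case and by (\ref{eq:sigma}) in the second.
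By (\ref{eq:safe}), the point (\ref{eq:face}) lies in $G^\sharp$.

The points (\ref{eq:face}) form an internal set. So there is a visible
$\delta_{j-1}\leq\delta_j$ such that they remain in $G^\sharp$ when the
first $j-1$ coordinates of $v$ are changed by at most $\delta_{j-1}$.
This proves the claim for $j-1$, with
$\Delta_{j-1}=\{|\zeta|\leq\rho\}\times\Delta_j$.

For $j=0$, the claim says that the polydisk $\Psi(t,\Delta_0)$ has its
boundary in $G^\sharp$ for all $t$. Hence
$L_e(t)=\st W\cap\Psi(t,\Delta_0)$ is compact and open in its fiber, and
$t\mapsto[L_e(t)]$ is a lift of $\alpha$ in $\KK(W)^\sharp$. Moreover,
$e\in L_e(0)\subseteq L$.

\medskip
Finally, for $e\in L$, let $\Lambda(e)$ be the infimum of those
$\Lambda\geq 1$ for which there are a compact open $L'$ with
$e\in L'\subseteq L$ and a lift of $\alpha$ from $[L']$ with gauge at most
$\Lambda$. This is an internal function, and we have shown that its values
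are moderate. By (\ref{eq:sup}), one moderate $\Lambda$ works for all $e$.
By compactness, $L$ is the union of an internally finite family of such
sets $L'$. The union of the corresponding lifts is a lift of $\alpha$ from
$[L]$ with gauge at most $\Lambda$. \BOX


\section{Proof of theorem \ref{thm:1}}

From here on all objects are standard. A formula involves only finitely
many functions and parameters, and constant functions are slow. Replacing
functions by their graphs, we may therefore work without parameters in
the structure on $\CC$ whose relations are the zero sets of the members of
a countable set $\FF$ of slow functions. We take $\FF$ to contain
$z_1-z_2$ and to be closed under permuting, identifying and adding
variables.

We need a countable supply of domains which is closed under the
constructions of sections 3 and 4. To obtain one, fix a countable
elementary submodel, containing $\FF$, of a sufficiently large part of the
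universe of sets. Call a controlled domain, or a controlled closed set,
{\it listed} if it belongs to this submodel. Every construction above
takes listed objects to listed objects, provided that the morphisms and
functions used belong to the submodel and the constants are in $\QQ(i)$.
A domain has countably many components, so the components of a listed
domain are listed.

\subsection{Independent tuples}

For $W$ over $\CC^m\times\CC^n$ and $a\in\CC^m$, let $W_a^\circ$ be the
union of the compact open subsets of $W_a$. It is the union of countably
many of them.

\begin{definition}
For $a\in\CC^m$, let ${\rm cl}(a)$ be the set of all coordinates of
points of $W_a^\circ$, where $W$ ranges over the listed closed sets over
$\CC^m\times\CC^n$ for all $n$. The tuple $a$ is independent if
$a_i\notin{\rm cl}(a_1,\ldots,a_{i-1})$ for every $i$.
\end{definition}

By corollary~\ref{cor:thin}, ${\rm cl}(a)$ is a countable union of thin
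sets. In particular it is not all of $\CC$. Taking $W=\CC^m$ shows that it
contains each $a_i$.

\begin{lemma}\label{lem:onto}
Let $a\in\CC^m$ be independent. Let $L$ be a piece of a listed closed set
$W$ over a polydisk $U\ni a$. If $L_a\neq\emptyset$, then $L$ maps onto
$U$.
\end{lemma}

\pf We use induction on $m$, the case $m=0$ being trivial. Write
$a=(a',a_m)$ and $U=U'\times U''$, and let $E$ be the image of $L$.
Suppose that $\{a'\}\times U''$ is not contained in $E$. By
proposition~\ref{prop:identity}, it meets $E$ in a set of Hausdorff
dimension zero. So there is a closed disk $B\subset U''$ centered at $a_m$
such that $\{a'\}\times\partial B$ misses $E$. The part of $L$ over
$\{a'\}\times B$ is then a compact open subset of $W_{a'}$. This gives
$a_m\in{\rm cl}(a')$, a contradiction.

Hence $(a',q)\in E$ for every $q\in U''\cap\QQ(i)$. The slice of $W$ on
which the $m$-th coordinate is $q$ is listed, so by induction
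$U'\times\{q\}\subseteq E$. Since $E$ is closed in $U$, we get $E=U$. \BOX

\begin{cor}\label{cor:generic}
Let $a\in\CC^m$ be independent.
\begin{itemize}
\item[\rm (a)] Let $G\subseteq X$ be listed domains over $\CC^m$. A point
of $X_a$ lies in $G$ if and only if its component in $X$ meets $G$.
\item[\rm (b)] For a listed closed set $W$, the map $L\mapsto[L]$ is a
bijection from the set of compact open subsets of $W_a$ onto $\KK(W)_a$.
\end{itemize}
\end{cor}

\pf For (a), put $W=X\setminus G$. The intersection of $W$ with a sheet
of $X$ over a polydisk is a piece. By proposition~\ref{prop:identity}, it
is the whole sheet or is nowhere dense. So the interior of $W$ is a union
of components of $X$, and by lemma~\ref{lem:onto} it contains $W_a$. For
(b), apply lemma~\ref{lem:onto} to the symmetric difference of two pieces.
\BOX

\subsection{Matchings}

The following notion is modeled on the bijections between two fibers of a
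system of covering spaces.

\begin{definition}
Let $a,b\in\CC^m$ be independent. A matching $\sigma$ from $a$ to $b$ is a
family of bijections $X_a\ra X_b$, one for each listed domain $X$ over
$\CC^m$, with the following property. For any listed $X_1,\ldots,X_k$ and
any $e_i\in(X_i)_a$, the points $(e_1,\ldots,e_k)$ and
$(\sigma e_1,\ldots,\sigma e_k)$ lie in the same component of the fiber
product of the $X_i$.
\end{definition}

Since graphs of morphisms are open and closed, a matching commutes with
every morphism from a fiber product of listed domains to a listed domain.
By corollary~\ref{cor:generic}(a), it preserves every listed open subset
of such a product. The inverse of a matching is a matching, and for $m=0$
the identity is a matching.

\begin{prop}\label{prop:extend}
Let $\sigma$ be a matching from $a$ to $b$, and let $c\notin{\rm cl}(a)$
and $c'\notin{\rm cl}(b)$. There is a matching $\sigma^+$ from $(a,c)$ to
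$(b,c')$ such that $\sigma^+(p,c)=(\sigma p,c')$ on $Y\times\CC$, for every
listed domain $Y$ over $\CC^m$.
\end{prop}

\pf For a listed domain $X$ over $\CC^m\times\CC$ and $q\in\QQ(i)$, let
$X^q$ be the part of $X$ over $\CC^m\times\{q\}$. It is a listed domain
over $\CC^m$. Say that points $e$ over $(a,c)$ and $e'$ over $(b,c')$ of
$X$ {\it correspond} if there are $q\in\QQ(i)$ and $p\in(X^q)_a$ with
$p\sim e$ and $\sigma p\sim e'$. In that case $e$ and $e'$ lie in the same
component of $X$. By proposition~\ref{prop:components}, the relation $\sim$
defines a listed open subset of $X^q\times_{\CC^m}X^{q'}$, which $\sigma$
preserves. So if $e$ and $e'$ correspond, then $\sigma p\sim e'$ for
{\it every} $q$ and every $p\in(X^q)_a$ with $p\sim e$.

Let $\tilde X$ be the fiber product of $X$ with another listed domain, and
let $\phi:\tilde X\ra X$ be the projection. Suppose that $e$ and $e'$
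correspond and that $\phi(\tilde e)=e$. We claim that $\tilde e$
corresponds to a point of $\phi^{-1}(e')$. Choose $q\in\QQ(i)$ close to $c$
and $p\in(\tilde X^q)_a$ with $p\sim\tilde e$. Then $\phi(p)\sim e$, and so
$\phi(\sigma p)=\sigma\phi(p)\sim e'$. Consider
$$ G=\{(u,w)\in\tilde X^q\times_{\CC^m}X:\ w=\phi(\tilde w)\mbox{ for some }
\tilde w\sim u\}. $$
This is a listed domain over $\CC^{m+1}$, by
proposition~\ref{prop:components} and lemma~\ref{lem:ops}. It contains
$(\sigma p,\phi(\sigma p))$, which lies in the same component of
$\tilde X^q\times_{\CC^m}X$ as $(\sigma p,e')$. The latter point is over the
independent tuple $(b,c')$, so it lies in $G$ by
corollary~\ref{cor:generic}(a). This proves the claim. The same statement
holds with the two sides exchanged.

There are only countably many points of listed domains over $(a,c)$ and
over $(b,c')$. Start with the corresponding points $(a,c)$ and $(b,c')$ of
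$\CC^{m+1}$, and use the claim to adjoin these points one at a time,
alternating sides. We obtain sequences $(e_i)$ and $(e_i')$ which exhaust
the two sides, such that $(e_1,\ldots,e_k)$ and $(e_1',\ldots,e_k')$
correspond in the fiber product for every $k$. In particular they lie in
the same component. As diagonals are open and closed, $\sigma^+e_i=e_i'$
gives a well defined bijection for each domain, and $\sigma^+$ is a
matching. Projections take corresponding points to corresponding points,
and in $Y\times\CC$ the only point corresponding to $(p,c)$ is
$(\sigma p,c')$. This gives the last assertion. \BOX

\subsection{The back-and-forth system}

Let $\sigma$ be a matching from $a$ to $b$, and let $W$ be a listed closed
set over $\CC^m\times\CC^n$. By proposition~\ref{prop:pieces}, $\sigma$ acts
on $\KK(W)$. By corollary~\ref{cor:generic}(b), it gives a bijection between
the compact open subsets of $W_a$ and those of $W_b$. This bijection respects
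union, intersection and difference, since these are morphisms. By
corollary~\ref{cor:thin}, the compact open sets form a basis of the locally
compact Hausdorff space $W_a^\circ$, and likewise for $W_b^\circ$. Stone
duality now gives a bijection $\sigma:W_a^\circ\ra W_b^\circ$, determined by
the condition that $w\in L$ if and only if $\sigma w\in\sigma L$. Write
$y(w)$ for the last $n$ coordinates of $w$.

\begin{lemma}\label{lem:atomic}
Let $W_1,\ldots,W_k$ be listed closed sets, let $w_i\in(W_i)_a^\circ$, and
let $F\in\FF$. Then $F(a,y(w_1),\ldots,y(w_k))=0$ if and only if
$F(b,y(\sigma w_1),\ldots,y(\sigma w_k))=0$.
\end{lemma}

\pf Let $Z$ be the zero set of $F$ in the fiber product of the $W_i$ over
$\CC^m$. It is a listed closed set, and
$$ (L_1,\ldots,L_k)\longmapsto(L_1\times\cdots\times L_k)\cap Z $$
defines a morphism from the fiber product of the $\KK(W_i)$ to $\KK(Z)$. So
it commutes with $\sigma$. By continuity, $F$ is nonzero at
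$(w_1,\ldots,w_k)$ exactly when there are compact open sets $L_i\ni w_i$ for
which the right side is empty. This condition is preserved by $\sigma$ and by
its inverse. \BOX

\noindent
{\bf Proof of theorem \ref{thm:1}:} For a matching $\sigma$ from $a$ to $b$,
let $\bar\sigma$ send each coordinate of each $w\in W_a^\circ$ to the same
coordinate of $\sigma w$. Since $z_1-z_2\in\FF$, lemma~\ref{lem:atomic} shows
that $\bar\sigma$ is a well defined bijection from ${\rm cl}(a)$ onto
${\rm cl}(b)$, and that it preserves all the relations of our structure in
both directions. It sends $a_i$ to $b_i$.

Let $\sigma^+$ be as in proposition~\ref{prop:extend}. Then
$\overline{\sigma^+}$ extends $\bar\sigma$. Indeed, if $W^+$ is the pull back
of $W$ to $\CC^{m+1}\times\CC^n$, then $\sigma^+$ commutes with the natural
morphism $\KK(W)\times\CC\ra\KK(W^+)$. So it acts on the compact open subsets
of $W^+_{(a,c)}=W_a$ as $\sigma$ does.

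Now let $c\in\CC$. Either $c$ is in the domain of $\bar\sigma$, or we can
choose any $c'\notin{\rm cl}(b)$ and extend $\bar\sigma$ to a map of the same
kind which sends $c$ to $c'$. The same holds for the range. Thus the maps
$\bar\sigma$ form a back-and-forth system, and by induction on formulas they
preserve every formula.

Finally, apply proposition~\ref{prop:extend} to the identity matching with
$m=0$. It shows that any two points outside ${\rm cl}(\emptyset)$ satisfy the
same formulas. Hence $S$ or its complement is contained in
${\rm cl}(\emptyset)$, which is a countable union of thin sets. Since both
$\RR$ and its complement have positive Hausdorff dimension, $\RR$ is not
definable. \BOX


\section{Two examples}

In both examples we will construct several entire functions
$g_0,\ldots,g_k$ on the same space. They can be replaced by the single
function $f(z,u)=\sum u^jg_j(z)$ of one more variable, from which each $g_j$
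is definable by interpolation in $u$.

\subsection{Proof of theorem \ref{thm:2}}

We make poles accumulate by modifying two coordinates in turn, as in
Orevkov's embedding of the complement of a Cantor set in $\CC^2$ \cite{Or}.
Let
$$ \phi_k(x,y)=\left\{\begin{array}{ll}
(x,\ y(1-x/b_k)) & \mbox{if $k$ is odd,}\\
(x(1-y/b_k),\ y) & \mbox{if $k$ is even,}
\end{array}\right. $$
and let $\Phi_k=\phi_1\circ\cdots\circ\phi_k$. The constants $b_k$ will be
chosen successively, each very large. Once $b_1,\ldots,b_{k-1}$ are fixed,
$\Phi_k-\Phi_{k-1}$ has bounded degree and its coefficients tend to $0$ as
$b_k\ra\infty$. The same is true for the difference of the Jacobians, and for
the compositions which start with $\phi_j$ in place of $\phi_1$. Put
$\chi=\max(\psi-4,0)$. Since $\chi\ra\infty$, we can make each of these
differences at most $2^{-k}r^{\chi(r)}$ on the ball of radius $r$ for all
$r\geq 1$, and as small as we please on the ball of radius $k+2$.

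Then $\Phi_k$ converges to an entire map $\Phi$, and for each $k$ we have
$\Phi=\Phi_k\circ\Psi_k$ with $\Psi_k$ entire. Let $J$ be the Jacobian
determinant of $\Phi$. The function $f$ on $\CC^3$ formed from $J$ and the two
components of $\Phi$ satisfies $M_f(r)\leq r^{\psi(r)}$ for large $r$. It
defines the open set
$$ S=\{s\in\CC:\ \Phi(p)=(s,1)\mbox{ for some $p$ with }J(p)\neq 0\}, $$
which is nonempty because $\Phi$ is close to the identity on the ball of
radius $3$. It remains to make $\CC\setminus S$ uncountable.

Define rational functions $(x_k(s),y_k(s))$ by starting with $(s,1)$ and
applying $\phi_1^{-1},\phi_2^{-1},\ldots$ in turn. For $k$ odd,
$$ x_k=x_{k-1},\qquad y_k=\frac{y_{k-1}}{1-x_{k-1}/b_k}, $$
and for $k$ even the roles of $x$ and $y$ are exchanged. By induction, $x_k$
and $y_k$ have no common pole on $\PP^1$, and each keeps the poles it had
before. If $k$ is odd and $b_k$ is large, then within spherical distance $1/k$
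of each pole of $x_{k-1}$ there is a point where $x_{k-1}=b_k$ and
$y_{k-1}\neq 0$. This point is a pole of $y_k$. The analogous statement holds
for $k$ even. Since $x_0$ has a pole at $\infty$, the set $P$ of all poles of
all the $x_k$ and $y_k$ is nonempty and has no isolated points. So its closure
is uncountable.

If $s\in S$, then $\Phi_k$ has a holomorphic right inverse near $(s,1)$ for
every $k$. For all but finitely many $s'$, the only preimage of $(s',1)$ under
$\Phi_k$ is $(x_k(s'),y_k(s'))$. Hence $x_k$ and $y_k$ are bounded near $s$.
Thus the open set $S$ misses $P$, and therefore misses its closure. \BOX

\subsection{Proof of theorem \ref{thm:3}}

We use a limit of polynomial automorphisms, as in the construction of
Fatou--Bieberbach maps by Dixon and Esterle \cite{DE}. The growth is kept low
by choosing automorphisms of large degree whose inverses have degree $4$.

Let $N$ be so large that $q=(5/4)^N>4$ and
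$\theta=\log 4/\log(q/4)\leq\eps$. For $R\geq 16$, define an automorphism
$w=T_R(z)$ of $\CC^N$ by
$$ w_1=z_1+z_N^2/R,\qquad w_i=z_i+w_{i-1}^2/R\quad(2\leq i\leq N). $$
Solving for $z_2,\ldots,z_N$ and then for $z_1$, we find that if $r\geq 2$ and
$|w|\leq r$, then
\begin{equation}\label{eq:inverse}
|T_R^{-1}(w)-w|\leq 4r^4/R,\qquad |T_R^{-1}(w)|\leq r^4.
\end{equation}
Let $V_R=\{z:\ |z|<2|z_N|,\ |z_N|>R^2\}$. If $z\in V_R$ and $|u|\geq|z_N|$,
then $|z_i+u^2/R|\geq|u|^{3/2}-2|u|\geq|u|^{5/4}$. It follows that
$|w|=|w_N|\geq|z_N|^q$, so that $T_R(V_R)\subseteq V_{R^q}$.

Put $R_k=\exp(Aq^k)$, where $A\geq 16$ is large, and let
$\Phi_k=T_{R_1}^{-1}\circ\cdots\circ T_{R_k}^{-1}$, with $\Phi_0$ the
identity. By (\ref{eq:inverse}), $|\Phi_k|\leq r^{4^k}$ on the ball of radius
$r\geq 2$. Let $k(r)$ be the least $k\geq 0$ with
$\log 2r\leq(A/8)(q/4)^{k+1}$. For $k\geq k(r)$ we have
$(2r)^{4^{k+2}}\leq R_{k+1}^{1/2}$. So (\ref{eq:inverse}) and Cauchy's
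estimates on the ball of radius $2r$ give
$$ |\Phi_{k+1}(w)-\Phi_k(w)|\leq N(2r)^{4^k}\cdot 4r^4/R_{k+1}
\leq 4NR_{k+1}^{-1/2}\qquad(|w|\leq r). $$
Choose $A$ so that the sum of these bounds over all $k$ is at most $1$. Then
$\Phi_k$ converges to an entire map $\Phi$. By minimality of $k(r)$ we have
$4^{k(r)}\leq(\log 2r)^\theta$, and so
$|\Phi|\leq r^{(\log 2r)^\theta}+1$ on the ball of radius $r$. Thus the
components of $\Phi$ have logarithmic order at most $1+\eps$.

Since $k(2)=0$, we have $|\Phi(w)-w|\leq 1$ for $|w|\leq 2$. By Brouwer's fixed
point theorem, the image of $\Phi$ contains the closed unit ball. On the other
hand, it misses the open set $V_{R_1}$. For if $\Phi(w)\in V_{R_1}$, then
$\Phi_k(w)\in V_{R_1}$, and hence $w\in V_{R_{k+1}}$, for all large $k$, which
is impossible. Therefore
$$ S=\{s\in\CC:\ (0,\ldots,0,s)\in\Phi(\CC^N)\} $$
is bounded and contains the closed unit disk.

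We next define the integers. Let $r_n=\exp(2^n)$ for $n\geq 1$, and put
$$ E(z)=\prod_{j}(1-z/r_j),\qquad E_n(z)=\prod_{j\neq n}(1-z/r_j),\qquad
H(z)=z\sum_n\frac{n\,E_n(z)}{r_nE_n(r_n)}. $$
We have $|E_n(r_n)|\geq 1/2$ and
$\log\prod_j(1+r/r_j)=O(\log r\,\log\log r)$, so $E$ and $H$ are slow entire
functions. As $H(r_n)=n$, the values of $H$ at the zeros of $E$ are exactly the
positive integers. Hence $\ZZ$ is definable from $E$ and $H$.

We now conclude with the formula used by Frank \cite{Fr}:
$$ x\in\RR\iff(\forall n\in\ZZ)(\exists m\in\ZZ)\ \ nx-m\in S. $$
So the function $f$ formed from $E(z_1)$, $H(z_1)$ and the components of $\Phi$
defines $\RR$, and it has logarithmic order at most $1+\eps$. \BOX


\end{document}
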